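# The Torelli theorem for EPW sextics in odd characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, over $\mathbb Z[1/2]$, the period map identifies the moduli stack of EPW sextics without decomposable vectors with the complement of four explicit divisors in the integral canonical model of a Shimura variety. The proof rests on the EPW sextics associated to Gushel–Mukai surfaces.

We deduce a classification of supersingular EPW sextics and of their automorphisms. In particular, the Mathieu group $M_{12}$ acts on one of them in characteristic 3. We also obtain a criterion for good reduction.

## 1. Introduction

A Lagrangian subspace $A\subset\bigwedge^3V_6$ without decomposable vectors defines an EPW sextic $Y_A\subset\mathbb P(V_6)$ and a double cover $X_A$, which in general is a hyper-Kähler fourfold. The same subspaces govern Gushel–Mukai (GM) varieties [DK]. Over $\mathbb C$, O'Grady deduced from Verbitsky's theorem that $A$ is determined by its period [OG4]. Thus lattice theory can decide whether $X_A$ is smooth and can produce automorphisms, as in Beri's study of GM surfaces [Be].

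We show that the dictionary between Lagrangians and periods holds in every odd characteristic, and in families of mixed characteristic. Let $\mathcal M$ be the stack of Lagrangians without decomposable vectors, modulo $\mathrm{PGL}_6$. Let $\mathcal P$ be the integral canonical model of the period space. Let $\mathcal H\subset\mathcal P$ be the divisor of periods orthogonal to a vector of square $-2$, or to one of square $-4$ and divisibility 2.

**Theorem 1.1.** *The period map extends to an isomorphism of stacks over $\mathbb Z[1/2]$,*
$$\wp:\mathcal M\xrightarrow{\ \sim\ }\mathcal P-\mathcal H .$$

Sections 2 and 3 introduce the two sides, and Section 4 contains the proof.

The model for this statement is Madapusi Pera's open immersion theorem for K3 surfaces [MP1], and we extend the period map by his method. Yang [Y] studied periods of varieties of K3$^{[n]}$-type in positive characteristic. Fu and Moonen [FM] used periods to prove the Tate conjecture for GM fourfolds and sixfolds when $p\ge5$. To my knowledge, these works neither recover the Lagrangian from its period modulo $p$ nor determine which periods occur.

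Our argument needs no computation of the de Rham or crystalline cohomology of $X_A$. Lagrangians of GM surfaces and their duals give two divisors in $\mathcal M$, on which $\wp$ is a period map for K3 surfaces. Their images stay distinct modulo $p$, so $\wp$ cannot contract the special fibre. The affineness of the moduli space then yields the theorem.

Over $\mathbb C$, the description of the image is a conjecture of O'Grady, see [D]. We need it as an input and prove it in Appendix A, with no claim of priority for that step.

In Section 5 we classify supersingular Lagrangians and their automorphism groups, in the spirit of Ogus [Og]. This produces symmetries which are impossible over $\mathbb C$.

**Theorem 1.2.** *There is a Lagrangian over $\overline{\mathbb F}_3$, without decomposable vectors, whose stabilizer in $\mathrm{PGL}_6$ contains $M_{12}$.*

In Section 6 we prove a criterion of Néron–Ogg–Shafarevich type. We then bound the primes of bad reduction when the Picard rank is maximal. Characteristic 2 is not treated.

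### 1.1. Notations

We work one prime at a time: $p$ is odd, $R=\mathbb Z_{(p)}$, and $k$ is an algebraically closed field over $R$. We put $V_6=R^6$ and $G=\mathrm{PGL}(V_6)$. Decomposable vectors are non-zero. Stabilizers are taken as group schemes.

## 2. EPW sextics and Gushel–Mukai surfaces

### 2.1. Lagrangian subspaces

Let $\mathbb{LG}$ be the Lagrangian Grassmannian of $\bigwedge^3V_6$, of relative dimension 55 over $R$. Let $\Sigma$ be the locus of Lagrangians containing a decomposable vector. It is the image of an irreducible incidence scheme of relative dimension $9+45$, and $\Sigma_{\mathbb C}$ is a divisor [OG5]. So $\Sigma$ is an irreducible divisor containing no fibre, and it is ample.

Hence $\mathcal U=\mathbb{LG}-\Sigma$ is smooth and affine, with geometrically irreducible fibres. We set
$$\mathcal M=[\mathcal U/G],\qquad M=\operatorname{Spec}\mathcal O(\mathcal U)^G .$$
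After identifying $V_6$ with its dual, $A\mapsto A^\perp$ is an involution of $\mathcal U$.

**Lemma 2.1.** *The stack $\mathcal M$ is separated with finite stabilizers. Its coarse space is $M$, which is normal and of finite type over $R$.*

*Proof.* Suppose that a geometric point of $\mathcal U$ has an infinite stabilizer. Then so does a point with closed orbit. The reduced identity component of the latter stabilizer is reductive [Ri], so it contains a copy of $\mathbb G_m$. After conjugation this subgroup is diagonal, hence defined over $R$.

Its fixed scheme in $\mathcal U$ is non-empty and smooth over $R$, so it has a complex point. This is impossible, because all points of $\mathcal U_{\mathbb C}$ are GIT stable [OG5, Corollary 2.5.1].

Thus all stabilizers are finite. The remaining assertions follow from [Se] and [Al, Theorem 8.3.2]. ∎

### 2.2. Double EPW sextics

Let $F$ be the Lagrangian bundle on $\mathbb P(V_6)$ with fibres $F_v=v\wedge\bigwedge^2V_6$. Its determinant is $\mathcal O(-6)$. Write $Y_A^{\ge i}$ for the degeneracy scheme where $\dim(A\cap F_v)\ge i$, and $Y_A=Y_A^{\ge1}$. We check that O'Grady's local analysis [OG1] needs only that 2 is invertible.

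**Lemma 2.2.** *Let $K\subset\bigwedge^2k^5$ contain no decomposable vector. The product $\mu:\operatorname{Sym}^2K\to\bigwedge^4k^5$ is injective if $\dim K\le2$, and surjective if $\dim K=3$.*

*Proof.* Suppose that $\alpha\wedge\beta=0$ with $\alpha,\beta\in K$ non-zero. The bivector $\alpha$ is non-degenerate on a four-dimensional space $V_4$, and the equation forces $\beta\in\bigwedge^2V_4$. Since $\alpha\wedge\alpha\ne0$, the two vectors span a pencil. That pencil meets the Plücker quadric, a contradiction.

So $\ker\mu$ contains no non-zero tensor of rank at most 2. When $\dim K=3$, this means that $\mathbb P(\ker\mu)$ misses a cubic hypersurface, and so $\dim\ker\mu\le1$. ∎

**Lemma 2.3.**

1. *If $A\in\mathcal U(k)$ and $\dim(A\cap F_v)=3$, then $[v]$ is a reduced isolated point of $Y_A^{\ge3}$.*
2. *Let $O\supset R$ be a discrete valuation ring, and let $A\in\mathcal U(O)$ satisfy $Y_A^{\ge3}=\emptyset$. Then $X_A$ has a smooth projective model over $O$.*

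*Proof.* Near $[v]$, the degeneracy schemes are defined by a symmetric matrix on $K=A\cap F_v\subset\bigwedge^2(V_6/v)$ which vanishes at $[v]$. Up to sign, its derivative in the direction $u$ is $(\alpha,\beta)\mapsto v\wedge u\wedge\alpha\wedge\beta$. Its differential is therefore the transpose of $\mu$, and Lemma 2.2 gives 1.

In case 2, the same lemma shows that $Y_A-Y_A^{\ge2}$ is smooth over $O$. It also shows that, along $Y_A^{\ge2}$, the sextic is étale locally $\{xz=y^2\}\times\mathbb A^2_O$.

On the smooth locus there is an exact sequence
$$0\to\mathcal K\to F\to A^\vee\otimes\mathcal O\to\mathcal K^\vee\to0 .$$
So $\mathcal K(3)$ has trivial square and defines an étale double cover. By definition, $X_A$ is the normalization of $Y_A$ in this cover. Along $Y_A^{\ge2}$, the sheaf $\mathcal K$ represents the non-trivial divisor class of the cone. Hence $X_A$ is étale locally $\mathbb A^2\times\mathbb A^2_O$ there. ∎

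The condition $\dim(A\cap F_v)\ge3$ has codimension 6. So $Y_A^{\ge3}$ is empty for general $A$, in every characteristic.

### 2.3. Gushel–Mukai surfaces

Write $V_6=V_5\oplus Rv_0$ and trivialize $\bigwedge^5V_5$. The Grassmannian $G(2,V_5)$ is cut out by the Pfaffian quadrics $P_v(w,w')=v\wedge w\wedge w'$, which have rank 6 for $v\neq0$.

Let $B$ parametrize pairs $(W,q)$, where $W\subset\bigwedge^2V_5$ has rank 7 and $q$ is a non-degenerate symmetric form on $W$, such that:

- $Z_W=\mathbb P(W)\cap G(2,V_5)$ is a smooth threefold;
- $S=Z_W\cap\{q=0\}$ is a smooth surface;
- $W^\perp\subset\bigwedge^3V_5$ contains no decomposable vector.

By Bertini's theorem, $B$ is smooth over $R$ with non-empty geometrically irreducible fibres of dimension $21+28=49$. Each $S$ is a K3 surface of degree 10, so $B$ maps to the moduli stack $\mathcal K_{10}$.

The Grassmannian is arithmetically Cohen–Macaulay. Therefore $S$ is linearly normal, and $v\mapsto P_v|_W$, $v_0\mapsto q$ defines an isomorphism
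$$V_6\xrightarrow{\sim}H^0(\mathcal I_S(2)).\tag{1}$$
As in [OG3, DK, Be], the associated Lagrangian is
$$A(W,q)=\{\eta+v_0\wedge w\ :\ \eta\in\textstyle\bigwedge^3V_5,\ w\in W,\ \eta\wedge w'=-q(w,w')\text{ for all }w'\in W\}.$$
If we keep the Lagrangian and replace $v_0$ by $v_0+u$, then $q$ becomes $q+P_u$. So (1) depends, up to a scalar, only on the pair $(A,V_5)$.

**Proposition 2.4.**

1. *The Lagrangian $A(W,q)$ lies in $\mathcal U$.*
2. *The image of $B_k$ in $\mathcal K_{10}$ has dimension 19.*
3. *For $(W,q)\in B(k)$, the stabilizer of $A(W,q)$ is étale.*

*Proof.* 1. We have $A\cap\bigwedge^3V_5=W^\perp$, which contains no decomposable vector. Any other decomposable vector of $A$ has the form $(v_0+u)\wedge w$ with $[w]\in Z_W$. Then $w$ lies in the kernel of $q+P_u$. Since this quadric cuts out $S$ on $Z_W$, the surface would be singular at $[w]$.

2. Singular quadrics through $S$ form a hypersurface of degree 7 in $\mathbb PH^0(\mathcal I_S(2))$, and the Pfaffian system is a hyperplane contained in it. So the polarized surface determines that system up to finitely many choices.

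The system in turn determines the map to the Grassmannian, up to $\mathrm{PGL}(V_5)$. Indeed, the plane defined by $[w]\in Z_W$ is $\{v: P_v|_W\text{ is singular at }w\}$, because $Z_W$ is smooth of codimension 3.

Finally, for fixed $S\subset G(2,V_5)$, the form $q$ varies in a space of dimension 6. The fibres of $B_k\to\mathcal K_{10}$ thus have dimension at most $24+6$. This proves the claim, since $\dim\mathcal K_{10,k}=19$.

3. Let $\Gamma$ be the identity component of the stabilizer. By Lemma 2.3, $[V_5]$ is a reduced isolated point of $Y^{\ge3}_{A^\perp}$, so $\Gamma$ fixes it. Hence $\Gamma$ acts on $S\subset\mathbb P(W)$, compatibly with (1).

A K3 surface has no vector fields [RS], so $\Gamma$ acts trivially on $S$. It then acts trivially on $\mathbb P(W)$ and, by (1), on $\mathbb P(V_6)$. Thus $\Gamma=1$. ∎

## 3. The period map

### 3.1. Complex periods

Put
$$\Lambda=U^{\oplus2}\oplus E_8(-1)^{\oplus2}\oplus\mathbb Zg_1\oplus\mathbb Zg_2,\qquad g_1^2=g_2^2=-2.$$
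Let $\mathcal D$ be its period domain, and let $\widetilde O(\Lambda)$ be the group of isometries acting trivially on $\Lambda^\vee/\Lambda$. We set
$$\mathcal P_{\mathbb C}=[\mathcal D/(\widetilde O(\Lambda)/\pm1)],$$
with coarse space $P_{\mathbb C}$. Let $j$ be the isometry exchanging $g_1$ and $g_2$.

We call $x\in\Lambda$ *short* if $x^2=-2$, or if $x^2=-4$ and $x/2\in\Lambda^\vee$. The short vectors define a divisor $\mathcal H_{\mathbb C}$. By Eichler's criterion it has four components, given by $g_1$, by $g_2$, by $g_1+g_2$, and by a root of divisibility 1.

We use the following results of O'Grady.

- **(C1)** The period map of the $X_A$ extends to an open immersion $M_{\mathbb C}\to P_{\mathbb C}$ whose image misses $\mathcal H_{\mathbb C}$ [OG4, Theorem 1.3].
- **(C2)** We have $\wp(A^\perp)=j\wp(A)$ [OG2].
- **(C3)** The period of $A(W,q)^\perp$ is that of $(S^{[2]},H-2\delta)$. Here $H$ is the polarization of $S$, and $2\delta$ is the class of the exceptional divisor. See [OG3] and [Be, Appendix A].

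In (C3), the complement of the primitive cohomology of $S$ is generated by $\kappa=2H-5\delta$. This vector has square $-10$ and divisibility 2. Hence $\kappa/2$ is congruent to $g_1/2$ or to $g_2/2$ modulo $\Lambda$, and
$$\kappa/2\ne j(\kappa)/2\quad\text{in }\Lambda^\vee/\Lambda.\tag{2}$$

**Lemma 3.1.** *Both $\mathcal P_{\mathbb C}-\mathcal H_{\mathbb C}$ and $\mathcal M_{\mathbb C}$ have trivial stabilizers outside codimension 2.*

*Proof.* An isometry other than $\pm1$ which fixes a divisor of $\mathcal D$ is, up to sign, a reflection. Since $\Lambda^\vee/\Lambda$ has exponent 2, it is the reflection in a short vector. This settles the first case.

If $X_A$ is smooth, its automorphisms act faithfully on $H^2$, and its covering involution acts by $-1$ on $\Lambda$. So the stabilizer of $A$ injects into that of $\wp(A)$.

Outside codimension 2, one of $X_A$ and $X_{A^\perp}$ is smooth [Be, Section 2]. Since $A$ and $A^\perp$ have isomorphic stabilizers, we conclude by (C1). ∎

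### 3.2. The integral model

The lattice $\Lambda$ is self-dual at $p$. Let $\mathcal P_\infty$ be Kisin's canonical model over $R$ of the Shimura variety of $\mathrm{SO}(\Lambda)$, with hyperspecial level at $p$ and infinite level away from $p$.

Let $K^p\subset\widetilde O(\Lambda\otimes\widehat{\mathbb Z}^p)$ be the subgroup of elements with determinant in $\{1,-1\}$. It acts on $\mathcal P_\infty$, and we put
$$\mathcal P=[\mathcal P_\infty/(K^p/\pm1)],$$
with coarse space $P$. The stack $\mathcal P$ carries local systems $\mathbb L_\ell$ with fibre $\Lambda\otimes\mathbb Z_\ell$, for $\ell\ne p$, defined up to a common sign. The discriminant group of $\mathbb L_2$ is constant.

We need the following facts.

- **(I1)** The stack $\mathcal P$ is a quotient of a smooth quasi-projective $R$-scheme by a finite group. Its fibres are geometrically irreducible of dimension 20 [Ki, MP2]. In particular $P$ is normal and $\mathbb Q$-factorial.
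- **(I2)** A morphism $T_{\mathbb Q}\to\mathcal P_\infty$ extends uniquely to $T$ if $T$ is regular and formally smooth over $R$ [Ki]. The same holds if $T$ is the spectrum of a discrete valuation ring of mixed characteristic [KP].
- **(I3)** A geometric point $s$ has an even negative definite lattice $N(s)$ of special endomorphisms of its Kuga–Satake variety. This lattice embeds isometrically in each $\mathbb L_{\ell,s}$. Over $\mathbb C$ it is the lattice of Hodge classes. Specialization gives isometric embeddings of these lattices, and every pair $(s,x)$ with $x\in N(s)$ lifts to characteristic 0. See [MP2] and [AGHM, Section 4].
- **(I4)** The complex period map of $\mathcal K_{10}$, with primitive cohomology identified with $\kappa^\perp$, extends to a quasi-finite morphism to $\mathcal P$. At the image $s$ of $(S,H)$, the lattice $N(s)$ contains $\kappa$, and the complement of $\kappa$ is the primitive Picard lattice of $S$. The same holds for $j(\kappa)$. See [MP1, Sections 4 and 5], which include the case $p=5$.

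Let $\mathcal H$ be the closure of $\mathcal H_{\mathbb Q}$. By (I3), $s$ lies in $\mathcal H$ if and only if $N(s)$ contains a short vector, where divisibility is measured in $\mathbb L_{2,s}$.

**Proposition 3.2.** *The period map extends to a morphism $\wp:\mathcal M\to\mathcal P$ over $R$.*

*Proof.* Where $X_A$ is smooth, the period map is defined over $\mathbb Q$. There it pulls $\mathbb L_\ell$ back to the primitive part of $H^2(X_A,\mathbb Z_\ell(1))$, up to sign [An, Bi].

Pull back the tower $\mathcal P_\infty$ to the generic point of $\mathcal U$. By (C1) and Lemma 3.1, it is unramified at all codimension one points of $\mathcal U_{\mathbb Q}$. By Lemma 2.3 and smooth proper base change, it is also unramified at the generic point of $\mathcal U_{\mathbb F_p}$. By purity it extends to a pro-étale cover $\mathcal U_\infty\to\mathcal U$.

By (C1) and normality, $\mathcal U_{\infty,\mathbb Q}$ maps to $\mathcal P_\infty$. This map extends equivariantly by (I2), and descends to $\mathcal U\to\mathcal P$. Its $G$-invariance extends from the generic point, because $G\times\mathcal U$ is normal and $\mathcal P$ has finite diagonal. ∎

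## 4. The Torelli theorem

A morphism of smooth $R$-schemes can be an open immersion over $\mathbb Q$ and still contract the special fibre. GM surfaces rule this out.

**Proposition 4.1.** *The map $\mathcal M_{\mathbb F_p}\to\mathcal P_{\mathbb F_p}$ is dominant.*

*Proof.* Consider the two maps $B\to P$ given by the periods of $A(W,q)^\perp$ and of $A(W,q)$. By (C2) and (C3), they agree over $\mathbb C$ with the two K3 period maps of (I4). Since $B$ is smooth over $R$ and $P$ is separated, they agree everywhere.

Let $z_1,z_2$ be the two images of the generic point of $B_{\mathbb F_p}$. By Proposition 2.4 and quasi-finiteness, both have closures of dimension 19.

The corresponding K3 surface is generic in a component of $\mathcal K_{10,\mathbb F_p}$. So it has geometric Picard rank one [Og, Theorem 2.9]. By (I4),
$$N(z_1)=\mathbb Z\kappa,\qquad N(z_2)=\mathbb Z\,j(\kappa).$$
The class of half a generator in $\Lambda^\vee/\Lambda$ is an invariant of the point. Hence $z_1\ne z_2$ by (2).

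The closure of $\wp(\mathcal M_{\mathbb F_p})$ is irreducible and contains two distinct irreducible subvarieties of dimension 19. So it has dimension 20. ∎

**Proposition 4.2.** *The induced map $f:M\to P$ is an isomorphism onto the complement of $\mathcal H$.*

*Proof.* The map $f$ is a local isomorphism at every point of codimension at most one. In characteristic 0 this is (C1). At the generic point of $M_{\mathbb F_p}$, Proposition 4.1 gives a local inclusion of discrete valuation rings with the same fraction field, and such an inclusion is an equality.

Choose generators $t_1,\dots,t_r$ of the $R$-algebra $\mathcal O(M)$. View them as rational functions on $P$, and let $D$ be the union of their polar divisors.

Since $P$ is $\mathbb Q$-factorial, $f^{-1}(D)$ is empty or has pure codimension one. At a generic point of it, $f$ would be a local isomorphism, so some $t_i$ would have a pole on $M$. Therefore $f^{-1}(D)=\emptyset$.

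As $P$ is normal, the $t_i$ define a morphism $P-D\to M$. It is inverse to $f$ generically, and hence everywhere.

The fibre $P_{\mathbb F_p}$ is irreducible and is not contained in $D$. So $D$ is the closure of $D_{\mathbb Q}$. Proposition A.1 identifies it with $\mathcal H$. ∎

It remains to pass from coarse spaces to stacks.

**Lemma 4.3.** *The generic points of $\mathcal M_{\mathbb F_p}$ and $\mathcal P_{\mathbb F_p}$ have trivial stabilizers.*

*Proof.* Near these points, both stacks are smooth, separated and Deligne–Mumford. For $\mathcal M$ this follows from Lemma 2.1 and Proposition 2.4(3).

The stabilizer acts on the strict henselization $O$, which is a discrete valuation ring with uniformizer $p$. The action is trivial on $O/p$, and it is faithful by Lemma 3.1.

We now apply Minkowski's argument. Suppose that an element has prime order $m$. Write it as $1+p^a\nu$, with $a\ge1$ and $\nu:O\to O$ additive and non-zero modulo $p$. Expand $(1+p^a\nu)^m=1$ modulo $p^{a+1}$ if $m\ne p$, and modulo $p^{a+2}$ if $m=p$. Since $p$ is odd, both cases give $\nu\equiv0 \pmod p$, a contradiction. ∎

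*Proof of Theorem 1.1.* By Proposition 4.2, the map $\mathcal U\to\mathcal P-\mathcal H$ is surjective with all fibres of dimension 35. Its source and target are regular, so it is faithfully flat. It is enough to show that
$$a:G\times\mathcal U\longrightarrow\mathcal U\times_{\mathcal P}\mathcal U$$
is an isomorphism. This morphism is finite by Lemma 2.1.

By Lemmas 3.1 and 4.3, there is an open subset $M'\subset M$, with complement of codimension at least 2, over which both stacks coincide with $M'$. Over $M'$, the morphism $a$ is an isomorphism.

By flatness, the target of $a$ is Cohen–Macaulay, and its part over $M-M'$ has codimension at least 2. The target is therefore normal by Serre's criterion. A finite birational morphism onto a normal scheme is an isomorphism. ∎

In particular, every Lagrangian without decomposable vectors has an étale stabilizer in odd characteristic.

## 5. Automorphisms of supersingular EPW sextics

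Let $k=\overline{\mathbb F}_p$, with Witt ring $W(k)$. We call $A\in\mathcal U(k)$ *supersingular* if the Kuga–Satake variety at $\wp(A)$ is supersingular.

**Definition 5.1.** A *supersingular datum* $(N,L,\epsilon)$ consists of:

- an even negative definite lattice $N$ with $N\otimes\mathbb Z_\ell\cong\Lambda\otimes\mathbb Z_\ell$ for all $\ell\ne p$;
- a self-dual lattice $L\subset N\otimes W(k)[1/p]$ such that $(L+\Phi L)/L$ has length one and $L^\Phi=N\otimes\mathbb Z_p$, where $\Phi=1\otimes\mathrm{Frob}$;
- an isometry $\epsilon$ from the 2-part of $N^\vee/N$ to $\Lambda^\vee/\Lambda$.

**Corollary 5.2.** *Isomorphism classes of supersingular Lagrangians correspond bijectively to isomorphism classes of supersingular data in which $N$ has no short vector. The stabilizer of the Lagrangian is $\operatorname{Aut}(N,L,\epsilon)/\pm1$.*

*Proof.* Let $V'$ be the negative definite rational quadratic space which is isometric to $\Lambda\otimes\mathbb Q_\ell$ at all $\ell\ne p$. Let $\mathcal L$ be the set of self-dual lattices $L\subset V'\otimes W(k)[1/p]$ with $(L+\Phi L)/L$ of length one.

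Howard and Pappas uniformize the supersingular locus for $\mathrm{GSpin}$ [HP, Sections 6.2 and 7.2]. After dividing by the centre, their result identifies the supersingular points of $\mathcal P_\infty(k)$ with
$$\mathrm{SO}(V')\backslash\big(\mathcal L\times\mathrm{SO}(\Lambda\otimes\mathbb A_f^p)\big).$$
The point $s=[L,g]$ has $N(s)=V'\cap L\cap g(\Lambda\otimes\widehat{\mathbb Z}^p)$.

Dividing by $K^p$ forgets the orientation and the level structure, except for $\epsilon$. We conclude by Theorem 1.1 and (I3). ∎

**Remark 5.3.** When $X_A$ is smooth, every vector of $N$ is the class of a line bundle on $X_A$. Indeed, it lifts to characteristic 0 together with $A$, by (I3) and Theorem 1.1. The lattice $L$ comes from the Kuga–Satake variety. We do not compare it integrally with the crystalline cohomology of $X_A$.

The next proof uses the Leech lattice, as Kondō did for supersingular K3 surfaces [Ko].

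*Proof of Theorem 1.2.* Write the Leech lattice in the standard coordinates, with form $\frac18\sum x_i^2$ [CS]. Let $a$ and $b$ be twice the indicator vectors of two complementary dodecads of the Golay code. They are fixed by $M_{12}$, and
$$a^2=b^2=6,\qquad a\cdot b=0.$$
Their span has no proper even overlattice, so it is primitive. Let $N$ be its orthogonal complement, with the sign of the form reversed.

*Construction of the datum.* The lattice $N$ has rank 22 and determinant 36, and its discriminant form is that of $\langle6\rangle^{\oplus2}$. The 2-part of this form is $\langle-\frac12\rangle^{\oplus2}$, as for $\Lambda$. Comparing ranks, determinants and discriminant forms gives $N\otimes\mathbb Z_\ell\cong\Lambda\otimes\mathbb Z_\ell$ for $\ell\ne3$ [N, Corollary 1.9.3].

The 3-part is an anisotropic plane over $\mathbb F_3$. Over $k=\overline{\mathbb F}_3$ it has two isotropic lines, which Frobenius exchanges. Let $L\subset N^\vee\otimes W(k)$ be the preimage of one of them. For any choice of $\epsilon$, the triple $(N,L,\epsilon)$ is a supersingular datum.

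The group $M_{12}$ acts faithfully on $N$ and trivially on $N^\vee/N$, so it preserves the datum. Having trivial centre, it injects into $\operatorname{Aut}(N,L,\epsilon)/\pm1$.

*There is no short vector.* The Leech lattice has no roots. Suppose that $x\in N$ has square $-4$ and $x/2\in N^\vee$. The class of $x/2$ has order 2 and integral square, so it is glued to $(a+b)/2$.

Then $(x+a+b)/2$ is a Leech vector of square 4 whose coordinates have sum 24. But the even minimal vectors have shape $(\pm4^2,0^{22})$ or $(\pm2^8,0^{16})$, so their coordinate sum is at most 16. The odd vectors have coordinate sum congruent to 4 modulo 8. This is a contradiction, and Corollary 5.2 applies. ∎

**Remark 5.4.** The group $M_{12}$ does not embed in $\mathrm{PGL}_6(\mathbb C)$, so this action does not lift to characteristic 0. It does embed in $\mathrm{PGL}_6(\mathbb F_3)$, through the ternary Golay code. The proof did not use this fact, which therefore gives an independent check on Theorem 1.1.

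## 6. Bounds on primes of bad reduction

Let $E$ be a finite extension of $\mathbb Q_p$, with ring of integers $O_E$. We say that $A\in\mathcal U(E)$ has *good reduction* if some $G(E)$-translate of $A$ lies in $\mathcal U(O_E)$. Unlike the criterion for K3 surfaces in [LM], the following one needs no extension of the field.

**Corollary 6.1.** *The Lagrangian $A$ has good reduction if and only if both of the following hold.*

1. *Inertia acts on $\prod_{\ell\ne p}\mathbb L_{\ell,\wp(A)}$ through $\pm1$. In this case $\wp(A)$ has a reduction $s$.*
2. *The lattice $N(s)$ contains no short vector.*

*Condition 2 is automatic if no eigenvalue of Frobenius on $\mathbb L_{2,s}$ is a root of unity.*

*Proof.* Condition 1 says that $\wp(A)$ lifts to $\mathcal P_\infty$ over the maximal unramified extension of $E$. By (I2) and descent, this holds exactly when $\wp(A)$ extends to a point of $\mathcal P(O_E)$.

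By Theorem 1.1, condition 2 says that the extension lies in $\mathcal M(O_E)$. Such a point comes from $\mathcal U(O_E)$, because every $\mathrm{PGL}_6$-torsor over $O_E$ is trivial. Finally, a power of Frobenius fixes $N(s)$, which gives the last assertion. ∎

Suppose now that $A\in\mathcal U(\mathbb C)$ has maximal Picard rank, meaning that $N=N(\wp(A))$ has rank 20. Its period is a CM point, so we may take $A$ over $\overline{\mathbb Q}$. The next bound is analogous to that of Goren and Lauter for CM curves of genus two [GL].

**Corollary 6.2.** *Let $e$ be the exponent of $N^\vee/N$. Then $A$ has potentially good reduction at every place above a prime $p>2e$.*

*Proof.* The Kuga–Satake variety has complex multiplication. So, after a finite extension, $\wp(A)$ has a reduction $s$.

Suppose that $N(s)$ contains a short vector $x$. Put $y=x$ if $x^2=-2$, and $y=x/2$ otherwise. Write $y=y_N+y'$, with $y_N\in N^\vee$ and $y'\perp N$.

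The lattice $N$ is primitive in $\mathbb L_\ell$ for $\ell\ne p$, and it is unimodular at $p$. Hence it is primitive in $N(s)$. Since $N$ has no short vector, $y'\ne0$. The number $c=-(y')^2$ therefore satisfies $0<c\le2$ and $ec\in\mathbb Z$. It follows that $c$ is a $p$-adic unit.

Consider the positive definite binary lattice $T=N^\perp\subset\Lambda$. For $\ell\ne p$ it represents $-c$ over $\mathbb Q_\ell$, by the vector $y'$. It also represents $-c$ over $\mathbb Q_p$, since it is unimodular there. It does not represent $-c$ over $\mathbb R$.

By Hilbert reciprocity, a binary form cannot fail to represent a non-zero rational number at exactly one place. So $s\notin\mathcal H$, and Theorem 1.1 applies. ∎

## Appendix A. The image of the complex period map

The polar divisor argument in Proposition 4.2 shows that $M_{\mathbb C}=P_{\mathbb C}-D_{\mathbb C}$ for a divisor $D_{\mathbb C}$. This divisor contains $\mathcal H_{\mathbb C}$ by (C1).

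**Proposition A.1.** *We have $D_{\mathbb C}=\mathcal H_{\mathbb C}$.*

*Proof.* Since $\Sigma_{\mathbb C}$ is irreducible, all units on $\mathcal U_{\mathbb C}$ are constant, and the same holds on $M_{\mathbb C}$. So the components of $D_{\mathbb C}$ are linearly independent in $\operatorname{Pic}(P_{\mathbb C})_{\mathbb Q}$. It suffices to show that this space has dimension at most 4; compare the computations in [LO].

By [BLMM], the space is spanned by Heegner divisors. By [Bo, Mc], their generating series is a modular form of weight 11 for the Weil representation of $A_1^{\oplus2}$. So it is enough to count such forms.

Let $\theta$ be the vector-valued theta series of $A_1$, of weight $1/2$, and let $\theta'$ be its Serre derivative. Their determinant is a non-zero multiple of $\eta^6$. The four forms
$$\theta\otimes\theta,\qquad\theta'\otimes\theta,\qquad\theta\otimes\theta',\qquad\theta'\otimes\theta'$$
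have weights $1,3,3,5$, and their determinant is a non-zero multiple of $\eta^{24}$.

This determinant has no zero on the upper half plane. At the cusp it has the least possible order, $0+\frac14+\frac14+\frac12$. By Cramer's rule, the four forms are a basis over the ring of scalar modular forms of level one.

In weight 11 the coefficients have weights $10,8,8,6$. Each of these spaces is one-dimensional, so the total dimension is 4. ∎

## References

[AGHM] F. Andreatta, E. Goren, B. Howard, K. Madapusi Pera, *Faltings heights of abelian varieties with complex multiplication*, Ann. of Math. 187 (2018).

[Al] J. Alper, *Adequate moduli spaces and geometrically reductive group schemes*, Algebr. Geom. 1 (2014).

[An] Y. André, *On the Shafarevich and Tate conjectures for hyperkähler varieties*, Math. Ann. 305 (1996).

[Be] P. Beri, *Double EPW sextics associated to Gushel–Mukai surfaces*, arXiv:2011.12223.

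[Bi] W. Bindt, *Hyperkähler varieties and their relation to Shimura stacks*, thesis, University of Amsterdam (2021).

[BLMM] N. Bergeron, Z. Li, J. Millson, C. Moeglin, *The Noether–Lefschetz conjecture and generalizations*, Invent. Math. 208 (2017).

[Bo] R. Borcherds, *The Gross–Kohnen–Zagier theorem in higher dimensions*, Duke Math. J. 97 (1999).

[CS] J. Conway, N. Sloane, *Sphere packings, lattices and groups*, Springer (1999).

[D] O. Debarre, *Gushel–Mukai varieties*, arXiv:2001.03485.

[DK] O. Debarre, A. Kuznetsov, *Gushel–Mukai varieties: classification and birationalities*, Algebr. Geom. 5 (2018).

[FM] L. Fu, B. Moonen, *The Tate conjecture for even dimensional Gushel–Mukai varieties in characteristic $p\ge5$*, preprint (2022).

[GL] E. Goren, K. Lauter, *Class invariants for quartic CM fields*, Ann. Inst. Fourier 57 (2007).

[HP] B. Howard, G. Pappas, *Rapoport–Zink spaces for spinor groups*, Compos. Math. 153 (2017).

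[Ki] M. Kisin, *Integral models for Shimura varieties of abelian type*, J. Amer. Math. Soc. 23 (2010).

[Ko] S. Kondō, *Maximal subgroups of the Mathieu group $M_{23}$ and symplectic automorphisms of supersingular K3 surfaces*, Int. Math. Res. Not. (2006).

[KP] M. Kisin, G. Pappas, *Integral models of Shimura varieties with parahoric level structure*, Publ. Math. IHÉS 128 (2018).

[LM] C. Liedtke, Y. Matsumoto, *Good reduction of K3 surfaces*, Compos. Math. 154 (2018).

[LO] R. Laza, K. O'Grady, *Birational geometry of the moduli space of quartic K3 surfaces*, Compos. Math. 155 (2019).

[Mc] W. McGraw, *The rationality of vector valued modular forms associated with the Weil representation*, Math. Ann. 326 (2003).

[MP1] K. Madapusi Pera, *The Tate conjecture for K3 surfaces in odd characteristic*, Invent. Math. 201 (2015).

[MP2] K. Madapusi Pera, *Integral canonical models for Spin Shimura varieties*, Compos. Math. 152 (2016).

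[N] V. Nikulin, *Integral symmetric bilinear forms and some of their applications*, Math. USSR Izv. 14 (1980).

[Og] A. Ogus, *Supersingular K3 crystals*, Astérisque 64 (1979).

[OG1] K. O'Grady, *Irreducible symplectic 4-folds and Eisenbud–Popescu–Walter sextics*, Duke Math. J. 134 (2006).

[OG2] K. O'Grady, *Dual double EPW-sextics and their periods*, Pure Appl. Math. Q. 4 (2008).

[OG3] K. O'Grady, *Double covers of EPW-sextics*, Michigan Math. J. 62 (2013).

[OG4] K. O'Grady, *Periods of double EPW-sextics*, Math. Z. 280 (2015).

[OG5] K. O'Grady, *Moduli of double EPW-sextics*, Mem. Amer. Math. Soc. 240 (2016).

[Ri] R. Richardson, *Affine coset spaces of reductive algebraic groups*, Bull. London Math. Soc. 9 (1977).

[RS] A. Rudakov, I. Shafarevich, *Inseparable morphisms of algebraic surfaces*, Math. USSR Izv. 10 (1976).

[Se] C. S. Seshadri, *Geometric reductivity over arbitrary base*, Adv. Math. 26 (1977).

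[Y] Z. Yang, *On irreducible symplectic varieties of K3$^{[n]}$-type in positive characteristic*, Adv. Math. 417 (2023).
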